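\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{qn}[thm]{Question}

\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\sfA{\mathsf{A}}
\def\sfD{\mathsf{D}}
\def\sfK{\mathsf{K}}
\def\sfT{\mathsf{T}}
\def\sfW{\mathsf{W}}
\def\mcH{\mathcal{H}}
\def\mcO{\mathcal{O}}
\def\mcS{\mathcal{S}}
\def\mfm{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
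\DeclareMathOperator{\thick}{thick}

\title{Thick subcategories of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent We classify the thick subcategories of the bounded derived category of coherent sheaves on the projective plane. Those which contain every complex supported on some curve are tensor ideals. Each of the others has a bounded t-structure with a length heart, restricted from an explicit tilt of coherent sheaves, and is determined by a set of closed points and a collection of bricks. In particular, there are no phantom thick subcategories, admissible or otherwise.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which complexes of coherent sheaves can be built from a given collection using shifts, cones, and direct summands? If one may also twist by line bundles then, by a theorem of Thomason \cite{Tho97}, the only obstruction is the support. If one may not, then on a projective variety the support says very little and one faces the problem of describing all thick subcategories. On a smooth curve this is tractable because every complex splits into its cohomology sheaves, so that thick subcategories come from abelian ones \cite{Bru07}. Elagin and Lunts \cite{EL21} show that a proper finitely generated thick subcategory on a smooth projective curve is the derived category of nilpotent representations of a quiver; see \cite{Ela24} for weighted curves.

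On a surface complexes do not split, and Gratz and Stevenson \cite{GS23} put $\PP^2$ first among their basic examples whose thick subcategories are not understood. Two families are known. There are Thomason's tensor ideals, and there are the admissible subcategories, which Pirozhkov \cite{Pir23} showed, in characteristic zero, to be generated by exceptional collections. His argument rests on the projection functors, which a general thick subcategory does not have. Most thick subcategories belong to neither family: think of the one generated by a stable bundle which is not rigid.

The purpose of this paper is to classify them all. We work over an algebraically closed field $k$ of any characteristic. Say that a thick subcategory of $\sfD^\mathrm{b}(\PP^2)$ \emph{contains a curve} if it contains every complex supported on some curve. A \emph{configuration} consists of a set $Z$ of closed points and a set $\mcS$ of isomorphism classes of objects of $\sfD^\mathrm{b}(\PP^2)$ such that for all $S,S'\in \mcS$:
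\begin{itemize}
\item[(C1)] $\End(S)=k$, and $\Hom(S,S'[i])=0$ if $i<0$, or if $i=0$ and $S\neq S'$;
\item[(C2)] $\Hom(S,S'(-1)[i])=0$ for $i\neq 1$;
\item[(C3)] for each $p\in Z$ the derived fibres at $p$ of the members of $\mcS$ are all concentrated in one and the same degree.
\end{itemize}
Two configurations are \emph{equivalent} if they differ by shifting all members of $\mcS$ by the same amount.

\begin{thm*}[Theorem~\ref{thm:classification}]
A thick subcategory of $\sfD^\mathrm{b}(\PP^2)$ which contains a curve is a tensor ideal. The remaining thick subcategories are in bijection with equivalence classes of configurations, via
\[
(Z,\mcS)\mapsto \thick(\mcS\cup\{\mcO_p\mid p\in Z\}).
\]
\end{thm*}

This is the same kind of answer as one has for a wild hereditary algebra, where thick subcategories correspond to sets of Hom-orthogonal bricks \cite{Bru07,Rin76}. One should not expect a list of the bricks, since those for the $3$-Kronecker quiver are among them. The substance of the theorem is that the bricks exist at all. It comes from the following statement, which replaces the splitting of complexes on a curve. The \emph{standard tilts} appearing in it are the tilts of $\coh\PP^2$ at the zero-dimensional sheaves, at the torsion sheaves, and at a slope in $\ZZ+\frac12$.

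\begin{thm*}[Theorem~\ref{thm:truncation} and Proposition~\ref{prop:length}]
If a thick subcategory $\sfT$ of $\sfD^\mathrm{b}(\PP^2)$ contains no curve, then one of the standard tilts restricts to a bounded t-structure on $\sfT$ whose heart is a length category.
\end{thm*}

So if $\sfT$ is proper then either it is a tensor ideal or it has a Jordan--H\"older theory. Here are some consequences.

\begin{thm*}[Section~\ref{ssec:consequences}]
Let $\sfT$ be a non-zero thick subcategory of $\sfD^\mathrm{b}(\PP^2)$.
\begin{itemize}
\item[(a)] The group $K_0(\sfT)$ is non-zero.
\item[(b)] If $\sfT$ is finitely generated and contains no skyscraper sheaf, then it is the derived category of nilpotent representations of a finite quiver.
\item[(c)] If $\sfT$ has a strong generator, for instance if it is admissible, then it is generated by an exceptional collection.
\end{itemize}
\end{thm*}

Part (a) extends Pirozhkov's theorem on phantoms from admissible subcategories to all thick ones, and (b) is the theorem of Elagin and Lunts one dimension up. No such statements hold for rational surfaces in general, as Krah's phantom \cite{Kra24} shows.

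Let us sketch the argument. A thick subcategory $\sfT$ is determined by the quasi-coherent complexes $Y$ such that $E\otimes Y$ has no cohomology for all $E\in\sfT$. In Section~\ref{sec:test} we use infinitesimal automorphisms of the plane to put $Y$ in general position with respect to every coherent sheaf at once. The main idea is in Section~\ref{sec:swap}. Having no cohomology, $E\otimes Y$ is a complex of representations of the $3$-Kronecker quiver, and so each of its fibres has a distinguished subspace. Exchanging the two copies of $Y$ in $(E\otimes Y)^{\otimes 2}$ shows that this subspace comes either from $E$ alone or from $Y$ alone. This dichotomy selects the tilt, and in Section~\ref{sec:truncation} we show that $\sfT$ is closed under the corresponding truncations. The classification is deduced in Section~\ref{sec:classification}, and we finish with examples and questions.

Some of the ingredients have close relatives elsewhere. Moving $Y$ is an infinitesimal form of Kleiman's transversality theorem \cite{Kle74,MS08}, and the rigidity of admissible subcategories under automorphisms is due to Kawatani and Okawa \cite{KO15}. The filtration we put on $Y$ is modelled on Kashiwara's t-structure \cite{Kas04}. The standard tilts are familiar from stability conditions \cite{Bri08} and perverse coherent sheaves \cite{AB10}, and the vanishing of $\Ext^2$ between our bricks parallels a result of Li and Zhao for stable objects \cite{LZ19}.

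\section{Preliminaries on the plane}

This section fixes notation and collects some standard facts.

\subsection{Conventions}

We set $X=\PP^2_k$ and $\omega=\mcO(-3)$. We write $\sfD$ for the unbounded derived category of quasi-coherent sheaves and $\sfK=\sfD^\mathrm{b}(\coh X)$ for its compact objects. Tensor products and pullbacks of complexes are derived. We write $H^i(M)$ for hypercohomology, $\mcH^i(M)$ for cohomology sheaves, and $\Hom^i(M,N)$ for $\Hom(M,N[i])$. Serre duality $H^i(M)^*\cong\Hom^{2-i}(M,\omega)$ holds for every $M\in\sfD$.

Points need not be closed, and $\eta$ is the generic point of $X$. Curves are integral. For a field-valued point $x$ we denote by $M(x)$ the cohomology of the derived fibre of $M$, a graded vector space. For $x\in X$ we let $I(x)$ be the injective hull of $k(x)$ and $\Gamma_xM$ the local cohomology complex of the stalk $M_x$. Thus $\Gamma_x\mcO=I(x)[-\codim x]$. We have $\Gamma_xM=0$ if and only if $M(x)=0$, and $M=0$ if this holds for all $x$. An object of $\sfK$ is \emph{punctual} if its support is a finite set of closed points.

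For a specialization closed $V\subseteq X$ let $\sfK_V$ consist of the objects supported in $V$. By \cite{Tho97} these are precisely the thick tensor ideals.

\begin{lem}\label{lem:ideal}
A thick subcategory $\sfT$ of $\sfK$ which contains a curve is a tensor ideal.
\end{lem}
\begin{proof}
Let $f$ be the equation of the curve, of degree $d$. The cone of $f\colon E\to E(d)$ lies in $\sfT$ for every $E\in\sfK$, so $\sfT$ is stable under twisting by $\mcO(\pm d)$. As $\mcO(d)$ is ample the $\mcO(nd)$ generate $\sfK$, and the claim follows.
\end{proof}

\subsection{Three kinds of heart}

A torsion pair $(\mathcal{T},\mathcal{F})$ in $\coh X$ gives a bounded t-structure on $\sfK$, whose heart consists of the complexes with $\mcH^{-1}\in\mathcal{F}$, $\mcH^0\in\mathcal{T}$ and no other cohomology \cite{HRS96}.

\begin{defn}
The \emph{standard tilts} are the following hearts:
\begin{itemize}
\item $\sfA_+$, for which $\mathcal{T}$ consists of the sheaves of finite length;
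\item $\sfA_-$, for which $\mathcal{T}$ consists of the torsion sheaves;
\item $\sfA_\beta$ with $\beta\in\ZZ+\frac12$, for which $\mathcal{T}$ consists of the sheaves all of whose non-zero torsion-free quotients have slope greater than $\beta$.
\end{itemize}
\end{defn}

In each of these the punctual objects are the sheaves of finite length, and they form a Serre subcategory. For objects $A,B$ of a standard tilt we have
\begin{equation}\label{eq:negative}
\Hom^i(A,B(-m))=0\quad\text{for } i<0 \text{ and } m\geq0.
\end{equation}
The hearts $\sfA_\pm$ are defined by local conditions, and are stable under twisting.

\begin{lem}\label{lem:bounded}
Let $A\in\sfA_\pm$ and let $Z$ be a set of closed points near each of which $\mcH^{-1}(A)$ is torsion-free. Then the punctual subobjects of $A$ supported in $Z$ have bounded length.
\end{lem}
\begin{proof}
If $P$ is such a subobject then $\mcH^{-1}(A/P)$ has no punctual subsheaf, so $P_p$ embeds in $H^0(\Gamma_pA)$. With $F=\mcH^{-1}(A)$, the length of this module is at most that of $(F^{\vee\vee}/F)_p\oplus H^0(\Gamma_p\mcH^0(A))$. This is finite, and is zero for almost all $p\in Z$.
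\end{proof}

\subsection{The generic line}

Let $K$ be the function field of the dual plane, let $\Lambda\cong\PP^1_K$ be the generic line in $X_K$, and let $\zeta$ be its generic point. The projection $\lambda\colon\Lambda\to X$ is flat and its image is the set of non-closed points. Hence $\lambda^*$ is an exact functor from $\sfA_+$ to $(\coh\Lambda)[1]$, and from $\sfA_-$ to the heart whose objects are the $V[1]\oplus G$ with $V$ a vector bundle and $G$ torsion. In both cases it kills exactly the punctual objects.

Every complex of quasi-coherent sheaves on $\Lambda$ is the sum of its shifted cohomology sheaves. A quasi-coherent sheaf $N$ on $\Lambda$ is \emph{generically generated} if its global sections span $N(\zeta)$. It then receives a map with torsion cokernel from a sum of copies of $\mcO$, so
\begin{equation}\label{eq:gg}
H^1(N(m))=0\text{ for }m\geq-1\quad\text{and}\quad\Hom(N,\mcO(m))=0\text{ for }m<0.
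\end{equation}

\section{Test objects}\label{sec:test}

From now on $\sfT$ is a thick subcategory of $\sfK$. Set
\[
\sfT^\circ=\{Y\in\sfD\mid H^*(E\otimes Y)=0\text{ for all }E\in\sfT\}.
\]
This is the right orthogonal of $\sfT^\vee$, and is closed under shifts, cones, sums and products. By Neeman's localization theorem \cite{Nee92} an object $E\in\sfK$ lies in $\sfT$ if and only if $H^*(E\otimes Y)=0$ for all $Y\in\sfT^\circ$. In this section we show that it suffices to use rather special $Y$.

\subsection{General position}

\begin{defn}
An object $Y\in\sfD$ is \emph{transverse} if, for every $x\in X$, the complex $\Gamma_xY$ is a direct sum of shifts of $I(x)$. A \emph{test object} is a transverse object of $\sfT^\circ$.
\end{defn}

\begin{prop}\label{prop:transverse}
For each $Y\in\sfD$ there is a transverse object $Y^\sharp$ which generates the same localizing subcategory as $Y$.
\end{prop}
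\begin{proof}
Let $G=\mathrm{PGL}_3$, let $a\colon G\times X\to X$ be the action, and let $\rho$ and $\pi$ be the projections to $G$ and $X$. For a quasi-coherent sheaf $Q$ on $G$ supported at the identity and a quasi-coherent sheaf $N$ on $X$ put
\[
\Phi_Q(N)=\pi_*(\rho^*Q\otimes a^*N).
\]
As $(\rho,a)$ is an automorphism of $G\times X$ and $\pi$ is affine, this is exact and preserves filtered colimits in each variable. For the residue field we get $\Phi_k=\mathrm{id}$. Let $J$ be the injective hull of $k$ over $\mcO_{G,1}$ and set $Y^\sharp=\Phi_J(Y)$. The module $J$ is a countable union of modules of finite length, and $k$ has a finite resolution by finite sums of copies of $J$. So $Y$ and $Y^\sharp$ generate the same localizing subcategory.

In particular $\Phi_J$ preserves every localizing subcategory. It therefore preserves the triangles which decompose an object along a specialization closed subset, and so commutes with $\Gamma_x$. We claim that $\Phi_J(N)$ is an injective $\mcO_x$-module for every $\mfm_x$-power torsion $\mcO_x$-module $N$. Injectives are closed under extensions and filtered colimits, so we may take $N=k(x)$. Then $\Phi_J(N)$ is a module over
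\[
R=\mcO_{G\times X,(1,x)}/a^*\mfm_x.
\]
Using $(\rho,a)$ we identify $R$ with a localization of $\mcO_{G,1}\otimes_kk(x)$ and the module with $J\otimes_kk(x)$, which is the injective hull of the residue field of $R$. The map $(a,\pi)\colon G\times X\to X\times X$ is smooth, so $\pi^*\colon\mcO_x\to R$ is flat. Restriction along a flat map preserves injectives, and the claim follows.

Now represent $\Gamma_xY$ by a complex of torsion modules and apply the exact functor $\Phi_J$. The result has injective cycles, boundaries, and cohomology, and so is a sum of shifts of $I(x)$.
\end{proof}

Hence test objects detect membership in $\sfT$. Transversality is inherited by curves in the following sense.

\begin{lem}\label{lem:divisible}
Let $Y$ be transverse and let $\Spec R\to X$ be a morphism, where $R$ is a discrete valuation ring with closed point $q$. Then $\Gamma_q(Y_R)$ is a sum of shifts of the injective hull of $k(q)$, and the torsion submodule of $H^*(Y_R)$ is divisible.
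\end{lem}
\begin{proof}
If $x$ is the image of $q$ then $\Gamma_q(Y_R)=\Gamma_q((\Gamma_xY)_R)$, which is a sum of shifts of $\Gamma_q((\Gamma_x\mcO)_R)=\Gamma_qR$. The torsion submodule is the image of $H^*(\Gamma_qY_R)$.
\end{proof}

Call a point $x$ \emph{visible} if $Y(x)\neq0$ for some $Y\in\sfT^\circ$. By Proposition~\ref{prop:transverse} we may take $Y$ to be a test object. We put $Z(\sfT)=\{p\text{ closed}\mid\mcO_p\in\sfT\}$.

\begin{lem}\label{lem:visible}
A punctual object lies in $\sfT$ if and only if no point of its support is visible. In particular $Z(\sfT)$ is the set of closed points which are not visible. If $\sfT$ contains no curve then the generic point of every curve is visible.
\end{lem}
\begin{proof}
For punctual $P$ we have $H^*(P\otimes Y)=0$ if and only if $Y(p)=0$ for every $p$ in the support of $P$. This gives the first two statements.

Suppose that the generic point of a curve $D$ is not visible, and let $\nu\colon\widetilde D\to X$ be the normalization of $D$. Assume that $Y(p)\neq0$ for a test object $Y$ and a closed point $p\in D$. Then $\nu^*Y$ is the sum of its local cohomologies at closed points. By Lemma~\ref{lem:divisible} it has a shift of $I(q)$ as a summand, where $q$ lies over $p$. The functor $\nu^*$ preserves products, since $\nu_*\nu^*$ is tensoring with a perfect complex and $\nu_*$ is conservative and preserves products. A countable product of copies of $I(q)$ is not a torsion module. So $\prod_{\mathbb N}Y\in\sfT^\circ$ has non-zero fibre at the generic point of $D$, which is absurd. Thus no point of $D$ is visible. Then $E\otimes Y=0$ for all $E\in\sfK_D$ and $Y\in\sfT^\circ$, so $\sfT$ contains a curve.
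\end{proof}

\subsection{Weights}

By a \emph{Cousin complex} we mean a complex $C=(C^0\to C^1\to C^2)$, in degrees $0,1,2$, such that $C^c$ is a direct sum of sheaves $I(x)$ with $\codim x=c$. Its fibres are concentrated in degree zero. For a coherent sheaf $F$ the complex $F\otimes C$ is built from sums of the $\Gamma_xF$. The cohomology of $\Gamma_xF$ lies in degrees between the depth and the dimension of $F_x$, and consists of sheaves without higher cohomology. Therefore
\begin{equation}\label{eq:amplitude}
H^n(F\otimes C)=0\quad\text{unless}\quad0\leq n\leq\dim F,
\end{equation}
and if $F$ is torsion-free then $H^0(F\otimes C)$ embeds in $F(\eta)\otimes C(\eta)$.

\begin{lem}\label{lem:weights}
A transverse object $Y$ is represented by a complex of injectives with an increasing filtration, finite in each degree, whose quotients are $Y^j[-j]$ for Cousin complexes $Y^j$, $j\in\ZZ$. Moreover $\lambda^*Y\cong\bigoplus_j\lambda^*Y^j[-j]$.
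\end{lem}
\begin{proof}
Represent $Y$ by a complex of injectives which is minimal, i.e.\ in which the cycles are essential in each term \cite[Appendix~B]{Kra05}. The subquotient formed by the copies of $I(x)$ is a minimal complex representing $\Gamma_xY$. Since $\mcO_x$ is regular it is homotopy equivalent to a complex with zero differential, and so its differential is zero. Hence the differential of $Y$ strictly raises codimension.

Give a copy of $I(x)$ in degree $n$ the weight $n-\codim x$. The terms of weight at most $j$ form a subcomplex, and this is the filtration. The only components of the differential which change the weight go from $\eta$ to closed points, and these are killed by $\lambda^*$.
\end{proof}

We call the $Y^j$ the \emph{weight pieces} of $Y$. Given a standard tilt $\sfA$ and $E\in\sfK$, we denote by $E^i\in\sfA$ the cohomology objects of $E$ and by $\kappa_i\colon E^i\to E^{i-1}[2]$ the connecting maps.

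\begin{lem}\label{lem:ss}
Let $E\in\sfT$ and let $Y$ be a test object. Suppose there is an integer $e$ such that $H^n(E^i\otimes Y^j)=0$ for all $i,j$ whenever $|n-e|>1$.
\begin{itemize}
\item[(a)] We have $H^e(E^i\otimes Y^j)=0$ for all $i,j$.
\item[(b)] If the maps $H^{e-1}(E^i\otimes Y^j)\to H^{e+1}(E^{i-1}\otimes Y^j)$ induced by the $\kappa_i$ all vanish, then $H^*(E^i\otimes Y)=0$ for all $i$.
\end{itemize}
\end{lem}
\begin{proof}
Lift the truncation tower of $E$ to a finite filtration, split in each degree, of a bounded complex of vector bundles. Filter the complex of injectives $E\otimes Y$ by $i+j$. This filtration is finite in each degree, so we get a spectral sequence starting from the groups $H^n(E^i\otimes Y^j)$ and converging to $H^*(E\otimes Y)=0$. Its $r$th differential lowers $i+j$ by $r$ and raises $n$ by $r+1$. So only the first differential can be non-zero, and it goes from $n=e-1$ to $n=e+1$. This proves (a), and shows that the first differential is bijective.

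Up to signs this differential is the sum of the map induced by the $\kappa_i$ and the map induced by the connecting maps of $Y$. Under the hypothesis of (b) the latter is thus bijective. It is the direct sum over $i$ of the differentials in the analogous spectral sequences for the $E^i\otimes Y$, which therefore converge to zero.
\end{proof}

\section{Taking sides}\label{sec:swap}

We now use the fact that we are on the plane. Suppose $M\in\sfD$ has $H^*(M)=0$. By Beilinson's decomposition \cite{Bei78} there is a triangle
\begin{equation*}\tag{$*$}\label{eq:beilinson}
V_0\otimes\mcO(-2)\longrightarrow V_1\otimes\mcO(-1)\longrightarrow M\longrightarrow V_0\otimes\mcO(-2)[1],
\end{equation*}
where $V_0$ and $V_1=H^*(M(1))$ are graded vector spaces, possibly of infinite dimension. For a field-valued point $x$ we trivialize $\mcO(1)$ at $x$ and define
\[
U_x(M)\subseteq M(x)
\]
to be the span of the image of $H^*(M(1))$. It is also the kernel of $M(x)\to V_0\otimes k(x)[1]$. It is additive in $M$ and compatible with field extensions.

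\subsection{The swap}

\begin{prop}\label{prop:swap}
Let $E\in\sfK$ and $Y\in\sfD$ satisfy $H^*(E\otimes Y)=0$. Then the subspace $U_x(E\otimes Y)$ of $E(x)\otimes Y(x)$ has the form $A\otimes Y(x)$ or $E(x)\otimes B$.
\end{prop}
\begin{proof}
Put $M=E\otimes Y$ and $U=U_x(M)$. By \eqref{eq:beilinson} the object $M\otimes M$ has a three step filtration. The bottom piece is $V_1\otimes V_1\otimes\mcO(-2)$, the middle piece is a sum of shifts of $\mcO(-3)$, and the top piece is $V_0\otimes V_0\otimes\mcO(-4)[2]$. As $\mcO(-1)$ and $\mcO(-2)$ have no cohomology we deduce two things. First, $H^*(M\otimes M(2))=V_1\otimes V_1$, and its image in the fibre spans $U\otimes U$. Second, every map from $M\otimes M$ to a shift of $\mcO(-4)$ factors through the top piece, and the common kernel of these maps on the fibre is
\[
U'=U\otimes M(x)+M(x)\otimes U.
\]
So $U\otimes U$ and $U'$ are preserved by all automorphisms of $M\otimes M$. In particular they are preserved by the automorphism $\sigma$ of $E\otimes Y\otimes E\otimes Y$ which exchanges the two copies of $Y$.

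Let $A\subseteq E(x)$ and $B\subseteq Y(x)$ be the smallest subspaces with $U\subseteq A\otimes B$. Take homogeneous elements $u=\sum a_i\otimes b_i$ and $u'=\sum a'_l\otimes b'_l$ of $U$, and homogeneous functionals $\alpha$ on $E(x)$ and $\gamma$ on $Y(x)$. Applying $\alpha\otimes\gamma$ to the second factor of $\sigma(u\otimes u')\in U\otimes U$ shows that
\[
\Big(\sum\gamma(b_i)a_i\Big)\otimes\Big(\sum\alpha(a'_l)b'_l\Big)\in U.
\]
The two factors range over spanning sets of $A$ and $B$, so $U=A\otimes B$.

If the proposition failed we could choose homogeneous elements $a\in A$ and $b\in B$ which are non-zero, and $a'\notin A$ and $b'\notin B$. Then $(a\otimes b)\otimes(a'\otimes b')$ lies in $U'$. Its image under $\sigma$ is $\pm(a\otimes b')\otimes(a'\otimes b)$, which does not, as neither factor lies in $U$.
\end{proof}

\begin{defn}
A point $x$ is \emph{polarized} if there are $E_0\in\sfT$ and a test object $Y_0$ such that $U_x(E_0\otimes Y_0)$ is not of the form $E_0(x)\otimes B$.
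\end{defn}

This depends only on the image of $x$ in $X$, and polarized points are visible. Suppose $x$ is polarized. Applying the proposition to $E\oplus E_0$ and $Y\oplus Y_0$ we see that every $E\in\sfT$ has a unique subspace $E(x)^+\subseteq E(x)$ with
\[
U_x(E\otimes Y)=E(x)^+\otimes Y(x)\quad\text{for all test objects }Y.
\]
Suppose instead that $x$ is not polarized, and that some object of $\sfT$ has non-zero fibre at $x$. Then, again by additivity, every test object $Y$ has a unique subspace $Y(x)^+\subseteq Y(x)$ with
\[
U_x(E\otimes Y)=E(x)\otimes Y(x)^+\quad\text{for all }E\in\sfT.
\]

\subsection{Specialization}

We next compare these subspaces at different points. Let $R$ be a discrete valuation ring with a morphism $\Spec R\to X$, and let $\xi$ and $q$ be its generic and closed points. For an $R$-module $N$ write $\overline N=N/\mfm_qN$. For $E\in\sfT$ and a test object $Y$ there are decompositions of graded modules
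\[
H^*(E_R)=E_f\oplus E_t\quad\text{and}\quad H^*(Y_R)=Y_f\oplus Y_t
\]
into torsion-free and torsion parts, where $Y_t$ is divisible by Lemma~\ref{lem:divisible}. Complexes over $R$ split, so
\[
E(q)=\overline{E_f}\oplus\overline{E_t}\oplus\Tor_1(E_t,k(q))[1]\quad\text{and}\quad Y(q)=\overline{Y_f}\oplus\Tor_1(Y_t,k(q))[1].
\]

\begin{lem}\label{lem:dvr}
Set $N=(E_f\otimes Y_f)\cap U_\xi(E\otimes Y)$. Then $(E_f\otimes Y_f)/N$ embeds in a free $R$-module, and
\[
U_q(E\otimes Y)=\big(\overline{E_t}\otimes Y(q)\big)\oplus\overline N.
\]
\end{lem}
\begin{proof}
Put $M=E\otimes Y$. By \eqref{eq:beilinson} the quotient of $H^*(M_R)$ by the image of $V_1\otimes R$ embeds in a free module. So this image is the preimage of $U_\xi(M)$, that is, the sum of $N$ and the torsion submodule. Its image in $M(q)$ is $U_q(M)$.

The torsion submodule of $H^*(M_R)$ is
\[
(E_t\otimes Y_f)\oplus\Tor_1(E_t,Y_t)[1]\oplus(E_f\otimes Y_t).
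\]
In the fibre the first summand maps onto $\overline{E_t}\otimes\overline{Y_f}$ and the second onto $\overline{E_t}\otimes\Tor_1(Y_t,k(q))[1]$. The third is divisible and maps to zero.
\end{proof}

\begin{prop}\label{prop:dvr}
In this situation the following hold.
\begin{itemize}
\item[(a)] If $q$ is visible and $E_t\neq0$ for some $E\in\sfT$, then $q$ is polarized.
\item[(b)] If $\xi$ is polarized then so is $q$. In this case $Y_t=0$ for all test objects $Y$, and $E(q)^+=\overline{E_t}\oplus\overline{E_f^+}$ for all $E\in\sfT$, where $E_f^+=E_f\cap E(\xi)^+$.
\item[(c)] Suppose that $q$ is polarized, $\xi$ is not, and $E(\xi)\neq0$ for some $E\in\sfT$. Put $Y^+=Y_f\cap Y(\xi)^+$. Then one of the following holds for all $E\in\sfT$ and all test objects $Y$:
\begin{itemize}
\item[$(+)$] $\overline{Y^+}=Y(q)$ and $E(q)^+=\overline{E_t}\oplus\overline{E_f}$;
\item[$(-)$] $\overline{Y^+}=0$ and $E(q)^+=\overline{E_t}$.
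\end{itemize}
\end{itemize}
\end{prop}
\begin{proof}
(a) By the lemma $U_q(E\otimes Y)$ contains $\overline{E_t}\otimes Y(q)$ and meets $\Tor_1(E_t,k(q))[1]\otimes Y(q)$ trivially.

(b) Here $N=E_f^+\otimes Y_f$. Choose $E$ and $Y$ witnessing that $\xi$ is polarized, so that $0\neq E_f^+\neq E_f$ and $Y_f\neq0$. As $(E_f/E_f^+)\otimes Y_f$ embeds in a free module, $Y_f$ is not divisible, and so $\overline{Y_f}\neq0$. The formula of the lemma then shows that $q$ is polarized. For arbitrary $E$ and $Y$ we obtain
\[
E(q)^+\otimes Y(q)=\big(\overline{E_t}\otimes Y(q)\big)\oplus\big(\overline{E_f^+}\otimes\overline{Y_f}\big).
\]
Taking the witness for $Y$ gives the formula for $E(q)^+$. Taking the witness for $E$ gives $\overline{Y_f}=Y(q)$, and so $Y_t=0$.

(c) Here $N=E_f\otimes Y^+$, so
\[
E(q)^+\otimes Y(q)=\big(\overline{E_t}\otimes Y(q)\big)\oplus\big(\overline{E_f}\otimes\overline{Y^+}\big).
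\]
Fixing $E$ with $E_f\neq0$, we see that $\overline{Y^+}$ is either $Y(q)$ for all $Y$ or zero for all $Y$. The formulas for $E(q)^+$ follow.
\end{proof}

We call a curve \emph{special} if its generic point is an associated point of a cohomology sheaf of an object of $\sfT$. The torsion of $\lambda^*E$, for $E\in\sfT$, lies over the special curves.

\begin{cor}\label{cor:sign}
Suppose that $\sfT$ contains no curve.
\begin{itemize}
\item[(a)] Every point of a special curve is polarized. In particular, special curves do not meet $Z(\sfT)$.
\item[(b)] Suppose that $\eta$ is not polarized and that $E(\eta)\neq0$ for some $E\in\sfT$. Then the alternative which holds in Proposition~\ref{prop:dvr}(c), for $R=\mcO_{\Lambda,q}$, is the same for all closed points $q\in\Lambda$ lying over special curves.
\end{itemize}
\end{cor}
\begin{proof}
The generic point of a special curve is visible by Lemma~\ref{lem:visible}, and so is polarized by Proposition~\ref{prop:dvr}(a). Applying Proposition~\ref{prop:dvr}(b) to the local rings of the normalization proves (a).

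For (b), fix $E$ with $E(\eta)\neq0$. For a polarized point $x$ define a Laurent polynomial
\[
P_x=\sum_n\Big(\dim\big(E(x)^+\big)^n-\dim\big(E(x)/E(x)^+\big)^{n-1}\Big)t^n,
\]
where the superscripts $n$ and $n-1$ denote graded pieces. In Proposition~\ref{prop:dvr}(b) and (c) the contributions of $\overline{E_t}$ and $\Tor_1(E_t,k(q))[1]$ to $P_q$ cancel. So $P_q=P_\xi$ in the situation of (b), and $P_x$ is constant along each special curve. Any two curves in the plane meet, so $P_x$ is the same at all points of all special curves. On the other hand, let $r_n$ be the rank of $\mcH^n(E)$. Then $P_q$ is $\sum r_nt^n$ in case $(+)$ and $-\sum r_nt^{n+1}$ in case $(-)$, and these are different.
\end{proof}

\section{Truncations}\label{sec:truncation}

\subsection{The statement}

This section is devoted to the proof of the following theorem.

\begin{thm}\label{thm:truncation}
Suppose that $\sfT$ contains no curve. There is a standard tilt $\sfA$ such that the $\sfA$-cohomology objects of every object of $\sfT$ lie in $\sfT$, and such that $\sfW=\sfT\cap\sfA$ has the following properties:
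\begin{itemize}
\item[(i)] $\Hom^{-1}(\lambda^*A,\lambda^*B(-m))=0$ for all $A,B\in\sfW$ and $m\geq0$;
\item[(ii)] if $\sfA=\sfA_\beta$, then $Z(\sfT)=\varnothing$ and $c_1(A)-\beta\rk(A)>0$ for all non-zero $A\in\sfW$.
\end{itemize}
\end{thm}

Property (i) is automatic for $\sfA_\pm$, by the description of $\lambda^*\sfA_\pm$.

If every object of $\sfT$ has torsion cohomology we take $\sfA=\sfA_-$. The $E^i$ are then the cohomology sheaves, and $H^n(E^i\otimes Y^j)$ vanishes unless $n\in\{0,1\}$ by \eqref{eq:amplitude}. So Lemma~\ref{lem:ss}(b) applies with $e=0$ and we are done. For the rest of the section we assume that $E(\eta)\neq0$ for some $E\in\sfT$.

We need a description of $U_\zeta$. For $E\in\sfT$ the complex $\lambda^*E$ is a sum of shifts of line bundles and torsion sheaves. Let $\Sigma\subseteq\ZZ$ be the set of degrees of the line bundles which occur as $E$ varies. For a weight piece $C$ of a test object we have
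\[
\lambda^*C\cong C_f\oplus C_t[-1]
\]
with $C_f$ a torsion-free sheaf and $C_t$ a torsion sheaf. Let $C_a\subseteq C(\zeta)$ be the span of $H^0(C_f(a+1))$. These subspaces increase with $a$.

If $H^*(M)=0$ then $H^*(\Lambda,\lambda^*M(1))=H^*(M(1))\otimes K$ by \eqref{eq:beilinson}, so $U_\zeta(M)$ can be computed on $\Lambda$. Only sections of the cohomology sheaves contribute to the fibre at $\zeta$. Using Lemma~\ref{lem:weights} we obtain, up to the evident shifts,
\begin{equation}\label{eq:U}
U_\zeta(E\otimes Y)=\bigoplus_{\mcO(a),\,j}\mcO(a)(\zeta)\otimes Y^j_a,
\end{equation}
where $\mcO(a)$ runs over the line bundles in a decomposition of $\lambda^*E$.

\subsection{When the generic point is polarized}

Assume that $\eta$ is polarized. By \eqref{eq:U}, for each $a\in\Sigma$ either $C_a=C(\zeta)$ for all weight pieces $C$ of all test objects, or $C_a=0$ for all of them. Both cases occur. So there is a $\beta\in\ZZ+\frac12$ such that, for $a\in\Sigma$, the first holds when $a>\beta$ and the second when $a<\beta$. We take $\sfA=\sfA_\beta$.

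Every closed point of $X$ is dominated by a discrete valuation ring with generic point $\eta$, so $Z(\sfT)=\varnothing$ by Proposition~\ref{prop:dvr}(b). The same result, applied to the local rings of $\Lambda$, shows that $C_t=0$.

For $E\in\sfT$ let $F_i^+\subseteq\mcH^i(E)$ be the preimage of $E(\eta)^+$, and let $F_i^-$ be the quotient, which is torsion-free. By \eqref{eq:U} the sheaf $\lambda^*F_i^+$ is a sum of torsion sheaves and line bundles $\mcO(a)$ with $\beta<a\in\Sigma$. Likewise $\lambda^*F_i^-$ is a sum of line bundles $\mcO(a)$ with $\beta>a\in\Sigma$. So the non-zero torsion-free quotients of $F_i^+$ have slope greater than $\beta$ and the non-zero subsheaves of $F_i^-$ have slope less than $\beta$. Hence there are triangles
\[
F_{i-1}^-[1]\longrightarrow E^i\longrightarrow F_i^+.
\]
Properties (i) and (ii) follow at once, using Lemma~\ref{lem:visible} to exclude punctual objects.

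Let $C$ be a weight piece of a test object. A class in $H^0(F_i^-\otimes C)$ is determined by its value at $\eta$, and $\lambda^*F_i^-\otimes C_f$ has no sections, so $H^0(F_i^-\otimes C)=0$. By \eqref{eq:amplitude} the group $H^n(E^i\otimes C)$ therefore vanishes unless $0\leq n\leq2$. Lemma~\ref{lem:ss}(a), with $e=1$, gives $H^1(E^i\otimes C)=0$. By Lemma~\ref{lem:ss}(b) the next lemma finishes the proof of the theorem in this case.

\begin{lem}
We have $H^2(E^i\otimes C)=0$ for all $E\in\sfT$ and all $i$.
\end{lem}
\begin{proof}
Consider the standard truncation triangle $C'\to C\to Q[-2]$, where $Q=\mcH^2(C)$ is supported at closed points. We first show that $H^2(E^i\otimes C')=0$.

Put $N=F_i^+\otimes C'$. Then $\lambda^*N=\lambda^*F_i^+\otimes C_f$, and $C_f(a+1)$ is generically generated for $\beta<a\in\Sigma$. By \eqref{eq:gg} we get $H^1(\Lambda,\lambda^*N(m))=0$ for $m\geq0$. So multiplication by the equation of $\Lambda$ is injective on $H^2(N(m))\otimes K$ for all $m\geq0$. The colimit of these maps is $H^2(X_K\setminus\Lambda,N)$. This vanishes, since $X_K\setminus\Lambda$ is affine and $N$ has no cohomology sheaves above degree one. Thus $H^2(N)=0$. Next, $F_{i-1}^-\otimes C'$ has no cohomology sheaves above degree one and its $\mcH^1$ is torsion, so its $H^3$ vanishes. Hence $H^2(E^i\otimes C')=0$.

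It remains to see that $Q=0$. From $H^1(E^i\otimes C)=0=H^2(E^i\otimes C')$ we get $H^{-1}(E^i\otimes Q)=0$ for all $E$ and $i$. The stalk $Q_p$ is a quotient of an injective module, so it is divisible and $Q_p^*=\Hom_k(Q_p,k)$ is a torsion-free $\mcO_p$-module. Dualizing gives $\Ext^1_{\mcO_p}(E^i_p,Q_p^*)=0$, and localizing at $\eta$ gives
\[
\Hom_{k(\eta)}\big(F_{i-1}^-(\eta),\,Q_p^*\otimes k(\eta)\big)=0.
\]
We can choose $E$ and $i$ with $F_{i-1}^-\neq0$, so $Q_p=0$.
\end{proof}

\subsection{When it is not}

Assume now that $\eta$ is not polarized. We take $\sfA=\sfA_+$ or $\sfA=\sfA_-$ according to the sign provided by Corollary~\ref{cor:sign}(b), choosing $\sfA_+$ if there are no special curves.

Fix a weight piece $C$ of a test object. By \eqref{eq:amplitude} we have $H^n(A\otimes C)=0$ for $A\in\sfA$ and $|n|>1$. So Lemma~\ref{lem:ss}(a), with $e=0$, gives
\begin{equation}\label{eq:H0}
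H^0(E^i\otimes C)=0\quad\text{for all }E\in\sfT\text{ and all }i.
\end{equation}
We must show that $\kappa_i$ induces the zero map $H^{-1}(E^i\otimes C)\to H^1(E^{i-1}\otimes C)$.

To do so we turn such maps into morphisms between coherent objects. Let $A,B\in\sfA$, and take
\[
w\in H^{-1}(B\otimes C)\quad\text{and}\quad\varphi\in H^1(A\otimes C)^*=\Hom(A\otimes C,\omega[1]).
\]
We may view these as maps $B^\vee\to C[-1]$ and $C[-1]\to A^\vee\otimes\omega$. Their composite is the transpose of a map $A\to B\otimes\omega$, which we call the \emph{contraction} of $\varphi$ and $w$. Given $\kappa\colon B\to A[2]$, the scalar $\varphi(\kappa w)$ is, up to sign, the Serre pairing of $\kappa$ with the contraction. Hence if $\kappa$ induces a non-zero map $H^{-1}(B\otimes C)\to H^1(A\otimes C)$ there is a non-zero contraction $A\to B\otimes\omega$.

\begin{lem}\label{lem:contraction}
Let $A,B\in\sfA$ be such that $\lambda^*A$ and $\lambda^*B$ are isomorphic to pullbacks of cohomology objects of objects of $\sfT$. Then every contraction $A\to B\otimes\omega$ has punctual image in $\sfA$.
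\end{lem}
\begin{proof}
It is enough to show that the contraction vanishes on $\Lambda$. By \eqref{eq:U} the subspace $C_a$ is the same for all $a\in\Sigma$. Let $C^+\subseteq C_f$ be the saturated subsheaf with this generic fibre, and complete to a triangle
\[
C^+\longrightarrow\lambda^*C\longrightarrow C^-=(C_f/C^+)\oplus C_t[-1].
\]
For $a\in\Sigma$ the sheaf $C^+(a+1)$ is generically generated and contains all sections of $C_f(a+1)$. By \eqref{eq:gg} the quotient $(C_f/C^+)(a+1)$ has no sections, and so
\[
H^0(C^-(a))=0\quad\text{and}\quad\Hom(C^+(a),\mcO(-3))=0.
\]

The objects $\lambda^*A$ and $\lambda^*B$ are sums of objects $\mcO(a)[1]$, with $a\in\Sigma$, and of objects $G[1]$ in case $(+)$ or $G$ in case $(-)$. Here $G$ is a torsion sheaf supported over special curves. In case $(+)$ we have $G\otimes C^-=0$ by Proposition~\ref{prop:dvr}(c), while $G\otimes C^+$ is a torsion sheaf and so has no non-zero map to $\mcO(-3)$. In case $(-)$ we have $G\otimes C^+=0$ by Proposition~\ref{prop:dvr}(c), while $G\otimes C^-$ has no cohomology in negative degrees. So in both cases
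\[
H^{-1}(\lambda^*B\otimes C^-)=0\quad\text{and}\quad\Hom(\lambda^*A\otimes C^+,\mcO(-3)[1])=0.
\]
Thus $\lambda^*w$ factors through $C^+[-1]$, on which $\lambda^*\varphi$ vanishes.
\end{proof}

\begin{lem}\label{lem:points}
Let $A$ and $B$ be cohomology objects of objects of $\sfT$, and let $p$ be a closed point. If $\mcO_p$ is both a quotient of $A$ and a subobject of $B$, then $C(p)=0$.
\end{lem}
\begin{proof}
We first choose exact sequences in $\sfA$
\[
0\to P\to B\to B'\to0\quad\text{and}\quad0\to A'\to A\to P'\to0,
\]
with $P$ and $P'$ punctual, as follows. In case $(-)$ let $P$ be the maximal punctual subobject of $B$, which exists by Lemma~\ref{lem:bounded}, and let $P'=\mcO_p$. In case $(+)$ let $P=\mcO_p$ and $P'=\mcH^0(A)$. In the first case $B'$ has no non-zero punctual subobject, and in the second $A'=\mcH^{-1}(A)[1]$ has no non-zero punctual quotient. Either way, Lemma~\ref{lem:contraction} shows that all contractions $A'\to B'\otimes\omega$ are zero.

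In both cases there is a map $P\to P'$ with image $\mcO_p$. The composite $B'\to P[1]\to P'[1]\to A'[2]$ induces
\[
H^{-1}(B'\otimes C)\longrightarrow H^0(P\otimes C)\longrightarrow H^0(P'\otimes C)\longrightarrow H^1(A'\otimes C),
\]
which must be zero as there are no non-zero contractions. By \eqref{eq:H0} the first map is surjective and the last is injective, so the middle map is zero. But $H^0(-\otimes C)$ is exact on punctual sheaves by \eqref{eq:amplitude}, so the image of the middle map is $C(p)$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:truncation}. If $\kappa_i$ induced a non-zero map there would be a non-zero contraction $c\colon E^{i-1}\to E^i\otimes\omega$. By Lemma~\ref{lem:contraction} its image is punctual; let $p$ be a point of its support. Then $\mcO_p$ is a quotient of $E^{i-1}$ and a subobject of $E^i$, so $C(p)=0$ by Lemma~\ref{lem:points}. The transpose of $c$ factors through $C[-1]$, and so is killed by $\Gamma_p$. For perfect complexes $M,N$ over $\mcO_{X,p}$ the module $\Hom(\Gamma_pM,\Gamma_pN)$ is the completion of $\Hom(M,N)$. Hence $c$ vanishes after localizing at $p$, contrary to the choice of $p$. So Lemma~\ref{lem:ss}(b) applies to every test object, and $E^i\in\sfT$. \qed

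\section{The classification}\label{sec:classification}

\subsection{Finite length}

Suppose that $\sfT$ contains no curve, and let $\sfA$ and $\sfW$ be as in Theorem~\ref{thm:truncation}. Then $\sfW$ is the heart of a bounded t-structure on $\sfT$, and is closed under kernels, cokernels and extensions in $\sfA$. By Lemma~\ref{lem:visible} its punctual objects are the sheaves of finite length supported in $Z(\sfT)$.

\begin{lem}\label{lem:twist}
Let $S$ be a simple object of $\sfW$ which is not punctual. For all $A\in\sfW$ and $m\geq1$ we have $\Hom(A,S(-m))=0=\Hom(S,A(-m))$. Consequently $\Hom^i(A,S(-1))=0$ for $i\neq1$.
\end{lem}
\begin{proof}
We first observe that if $A,B\in\sfW$ and $f\colon A\to B(-m)$ is non-zero, then $sf\neq0$ for some form $s$ of degree $m$. Indeed, by Theorem~\ref{thm:truncation}(i) multiplication by the equation of $\Lambda$ is injective on $\Hom(A,B(-n))\otimes K$ for all $n\geq1$. So the $m$th power of this equation does not kill $f$, and it is a $K$-linear combination of forms defined over $k$.

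Suppose that $f\colon S\to S(-m)$ is non-zero. Then some $sf$ is an automorphism of $S$, so $S$ is a summand of the indecomposable object $S(-m)$. Thus $S\cong S(-m)$, which forces $S$ to be punctual. Hence $\Hom(S,S(-m))=0$.

Now let $f\colon A\to S(-m)$ be given, and let $A'$ be the intersection of the kernels of all maps $A\to S$. As $\Hom(A,S)$ is finite dimensional, $A/A'$ is a finite sum of copies of $S$. Each $sf$ vanishes on $A'$, and hence so does $f$. So $f$ factors through $A/A'$ and is zero. Dually, any map $S\to A(-m)$ factors through $A''(-m)$, where $A''$ is the sum of the images of the maps $S\to A$, and so is zero.

The last statement follows from \eqref{eq:negative} and the isomorphism $\Hom^i(A,S(-1))\cong\Hom^{2-i}(S,A(-2))^*$.
\end{proof}

\begin{prop}\label{prop:length}
Every object of $\sfW$ has finite length.
\end{prop}
\begin{proof}
If $\sfA=\sfA_\beta$ then $2(c_1-\beta\rk)$ is additive and takes positive integer values on non-zero objects, so we are done. Suppose then that $\sfA=\sfA_\pm$.

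We first find an additive function $\ell\colon\sfW\to\ZZ_{\geq0}$ which vanishes only on punctual objects. The function $r=-\rk$ is non-negative on $\sfA$. On objects of rank zero $c_1$ has constant sign, and vanishes only on the punctual ones. If all objects of $\sfW$ of rank zero are punctual we take $\ell=r$. Otherwise choose an indecomposable $G\in\sfW$ of rank zero with $|c_1(G)|>0$ minimal. Its support is connected, so it is a union of special curves, and by Corollary~\ref{cor:sign}(a) it does not meet $Z(\sfT)$. So $G$ has no non-zero punctual subobject or quotient in $\sfW$, and by minimality it is simple. By Lemma~\ref{lem:twist} the additive function $-\chi(-,G(-1))$ is non-negative on $\sfW$. On an object $A$ of rank zero its value is $c_1(A)c_1(G)$, by Riemann--Roch. So $\ell=r-\chi(-,G(-1))$ will do.

In an infinite ascending or descending chain of subobjects in $\sfW$ all but finitely many factors are therefore punctual. It is thus enough to bound, for each $A\in\sfW$, the lengths of the punctual subobjects and quotients of $A$ supported in $Z(\sfT)$. No special curve meets $Z(\sfT)$, so near each point of $Z(\sfT)$ the sheaf $\mcH^{-1}(A)$ is torsion-free and $\mcH^0(A)$ has finite length. The subobjects are bounded by Lemma~\ref{lem:bounded}. The quotients are quotients of the maximal punctual subsheaf of $\mcH^0(A)$, and so are bounded too.
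\end{proof}

\subsection{Configurations}

We use the following standard fact; see \cite{KY14} and \cite[Theorem~2.5]{Bon23}. If a set of objects $\mcS$ in a $k$-linear triangulated category satisfies (C1), then the extension closure of $\mcS$ is the heart of a bounded t-structure on $\thick(\mcS)$. This heart is a length category whose simple objects are the members of $\mcS$.

\begin{lem}\label{lem:quotient}
Let $(Z,\mcS)$ be a configuration and let $\sfT$ be the thick subcategory it generates. Let $\overline\sfW$ be the extension closure of $\mcS$ in $\sfK/\sfK_Z$.
\begin{itemize}
\item[(a)] The category $\overline\sfW$ is the heart of a bounded t-structure on $\sfT/\sfK_Z$, its simple objects are the members of $\mcS$, and every object of $\sfT/\sfK_Z$ is a sum of shifts of objects of $\overline\sfW$.
\item[(b)] In $\sfK/\sfK_Z$ we have $\Hom^i(A,B(-1))=0$ for $A,B\in\overline\sfW$ and $i\neq1$.
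\item[(c)] We have $Z(\sfT)=Z$, and $\sfT$ contains no curve.
\end{itemize}
\end{lem}
\begin{proof}
Let $S,S'\in\mcS$. By Serre duality and (C2) we have $\Hom^i(S',S(-2))=0$ for $i\neq1$. From the Koszul complex
\[
0\to\mcO(-3)\to\mcO(-2)^3\to\mcO(-1)^3\to\mcO\to0
\]
we get $\Hom^i(S',S(-3))=0$ for $i\leq0$. Dually, $\Hom^i(S,S')=0$ for $i\geq2$.

For $A,B\in\sfK$ there is, by \cite{Nee92}, a long exact sequence
\[
\cdots\to\bigoplus_{p\in Z}H^i\big(\Gamma_p(A^\vee\otimes B)\big)\to\Hom^i_\sfK(A,B)\to\Hom^i_{\sfK/\sfK_Z}(A,B)\to\cdots.
\]
If $A^\vee\otimes B$ is a vector bundle near each point of $Z$, then the left hand term vanishes for $i\neq2$. In that case the right hand map is bijective for $i\leq0$, injective for $i=1$, and surjective for $i\geq2$. By (C3) this applies to $A=S$ and $B=S'(m)$. So (C1), (C2) and the vanishing of $\Hom^i(S,S')$ for $i\geq2$ continue to hold in the quotient. This proves (a) and (b), since objects split when $\Hom^i$ vanishes on the heart for $i\geq2$.

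Let $A$ be a non-zero object of $\sfT/\sfK_Z$. By (a) and (b) every map $A\to A(-1)$ kills the summand of $A$ of lowest degree, so $A\not\cong A(-1)$. This shows that $\mcO_p\notin\sfT$ for $p\notin Z$. If $\sfT$ contained a curve $D$ then all closed points of $D$ would lie in $Z$. Then $\mcO_D\cong\mcO_D(-1)$ would be a non-zero object of $\sfT/\sfK_Z$, which is impossible.
\end{proof}

\begin{thm}\label{thm:classification}
The thick subcategories of $\sfK$ which contain a curve are the $\sfK_V$, where $V$ is a specialization closed subset containing a curve. The assignment
\[
(Z,\mcS)\mapsto\thick(\mcS\cup\{\mcO_p\mid p\in Z\})
\]
is a bijection from equivalence classes of configurations to the remaining thick subcategories.
\end{thm}
\begin{proof}
The first statement is Lemma~\ref{lem:ideal} together with \cite{Tho97}. The assignment lands in the correct set by Lemma~\ref{lem:quotient}(c).

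For surjectivity, suppose that $\sfT$ contains no curve. Put $Z=Z(\sfT)$ and let $\mcS$ consist of the simple objects of $\sfW$ which are not punctual. The other simple objects are the $\mcO_p$ with $p\in Z$, and by Proposition~\ref{prop:length} the simple objects generate $\sfT$. Condition (C1) is Schur's lemma and (C2) is Lemma~\ref{lem:twist}. For $S\in\mcS$ and $p\in Z$ both $\Hom^i(S,\mcO_p)$ and $\Hom^i(\mcO_p,S)$ vanish for $i\leq0$. By Serre duality $S(p)$ is concentrated in degree $-1$, which gives (C3).

For injectivity, suppose that two configurations generate $\sfT$. They have the same set of points $Z$ by Lemma~\ref{lem:quotient}(c). Call their sets of objects $\mcS$ and $\mcS'$, and let $\overline\sfW$ and $\overline\sfW{}'$ be the corresponding hearts in $\sfT/\sfK_Z$. Each $S\in\mcS'$ is indecomposable in the quotient, and so lies in $\overline\sfW[n(S)]$ for some integer $n(S)$. We claim that $n$ is constant.

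Let $S_1\neq S_2$ be members of $\mcS'$, and suppose that $\Hom^*(S_1,S_2(-1))$ and $\Hom^*(S_2,S_1(-1))$ both vanish in $\sfK$. Then $N=S_1^\vee\otimes S_2$ has $H^*(N(-1))=0=H^*(N(-2))$. So $N\cong V\otimes\mcO$ with $V=\Hom^*(S_1,S_2)$, and dualizing gives $V^*=\Hom^*(S_2,S_1)$. By (C1) both $V$ and $V^*$ lie in positive degrees, so $N=0$. Thus $S_1$ and $S_2$ have disjoint supports. But neither is punctual, by (C2), and any two curves meet. We may therefore assume that $\Hom^1(S_1,S_2(-1))\neq0$. This remains so in the quotient, as we saw in the proof of Lemma~\ref{lem:quotient}, and part (b) of that lemma gives $n(S_1)=n(S_2)$.

After a shift we thus have $\overline\sfW{}'\subseteq\overline\sfW$. Both are hearts of bounded t-structures, so they are equal and have the same simple objects. Finally, suppose that $S\in\mcS$ and $S'\in\mcS'$ become isomorphic in the quotient. Near each point of $Z$ they are shifted vector bundles with isomorphic generic fibres, so $S^\vee\otimes S'$ is a vector bundle there. The isomorphism and its inverse then lift uniquely to $\sfK$, and so $\mcS=\mcS'$.
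\end{proof}

\subsection{Consequences}\label{ssec:consequences}

\begin{cor}
Every non-zero thick subcategory $\sfT$ of $\sfK$ has $K_0(\sfT)\neq0$. If $\sfT$ corresponds to $(Z,\mcS)$ then $K_0(\sfT)$ is free on the set $Z\sqcup\mcS$.
\end{cor}
\begin{proof}
The second statement holds as $\sfT$ has a length heart with these simple objects. If $\sfT$ contains a curve $D$, then the class of $\mcO_D$ is already non-zero in $K_0(X)$.
\end{proof}

For a finite quiver $Q$ let $\sfD^\mathrm{b}_0(Q)$ be the thick subcategory of the derived category of $kQ$ generated by the simple modules at the vertices, i.e.\ the derived category of nilpotent representations.

\begin{cor}\label{cor:quiver}
Suppose that $\sfT$ contains no skyscraper sheaf. Then every indecomposable object $E\in\sfT$ is a shift of an object of $\sfW$, and has $\Hom^i(E,E)=0$ for $i\neq0,1$. If $\sfT$ is finitely generated then $\sfT\simeq\sfD^\mathrm{b}_0(Q)$, where $Q$ is the Ext-quiver of $\mcS$.
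\end{cor}
\begin{proof}
The first statement follows from Lemma~\ref{lem:quotient} and its proof, with $Z=\varnothing$. If $\sfT$ is finitely generated then $\mcS$ is finite. The Ext-algebra of $\mcS$ is $k^\mcS$ in degree zero and vanishes above degree one. It is therefore formal, as the higher products of classes of degree one in a strictly unital minimal model would have degree two. By \cite[Section~3]{EL21} an idempotent complete enhanced category generated by such a collection is equivalent to $\sfD^\mathrm{b}_0(Q)$.
\end{proof}

\begin{cor}
A thick subcategory $\sfT$ of $\sfK$ with a strong generator is generated by an exceptional collection. This applies in particular to every admissible subcategory.
\end{cor}
\begin{proof}
We may assume $\sfT\neq\sfK$. For a cohomological functor with values in a length category, the Loewy length of the total cohomology is subadditive on triangles. So it is bounded on a category with a strong generator.

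If $\sfT$ contained a curve with equation $f$, then all of its objects would be torsion. We could then apply the above to the stalks at the generic point of the curve, and the sheaves $\mcO/f^n$ would give a contradiction. So $\sfT$ contains no curve, and the objects of $\sfW$ have bounded Loewy length. The sheaves $\mcO/\mfm_p^n$ show that $Z(\sfT)=\varnothing$. Hence $\sfT\simeq\sfD^\mathrm{b}_0(Q)$, and $Q$ has no oriented cycles, since a cycle gives uniserial modules of every length. So the simple objects can be ordered to form an exceptional collection. Finally, an admissible subcategory inherits a strong generator from $\sfK$ by projection.
\end{proof}

\section{Examples}
\setcounter{subsection}{1}

We give a few configurations to show what the classification looks like in practice.

\begin{ex}
Let $\mcS$ be any set of Gieseker stable sheaves of positive dimension with the same reduced Hilbert polynomial. Stability and Serre duality show that $(\varnothing,\mcS)$ is a configuration. If the members of $\mcS$ are locally free then $(Z,\mcS)$ is a configuration for every $Z$. For instance, $\thick(\mcO,\mcO_p)$ has a length heart with simple objects $\mcO[1]$ and $\mcO_p$.
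\end{ex}

\begin{ex}
For $d\geq1$ the set $\{\mcO[1],\mcO(d)\}$ is a configuration with no points. So $\thick(\mcO,\mcO(d))\simeq\sfD^\mathrm{b}_0(Q)$, where $Q$ has two vertices, $\binom{d+2}{2}$ arrows in one direction, and $\binom{d-1}{2}$ arrows in the other. For $d=1$ this is the $3$-Kronecker quiver. Since (C2) passes to extensions, every set of Hom-orthogonal bricks for that quiver is a configuration.
\end{ex}

\begin{ex}
Suppose that $\sfT$ contains $\mcO(a)$ and $\mcO(b)$ with $a<b$, and contains no curve. There is a non-zero map $\mcO(a)\to\mcO(b)(-1)$. By Lemma~\ref{lem:quotient}, if $\mcO(a)\in\overline\sfW[n]$ then $\mcO(b)\in\overline\sfW[n+1]$. This cannot be arranged for all pairs among three line bundles. So any three distinct line bundles generate a tensor ideal, which must be $\sfK$.
\end{ex}

\begin{ex}
Every non-zero thick subcategory contains a skyscraper sheaf or an object $S$ such that $(\varnothing,\{S\})$ is a configuration. In the latter case $\thick(S)$ is minimal. Indeed, a non-zero thick subcategory of it contains a non-zero object $A$ of its heart, and hence the image of a composite $A\twoheadrightarrow S\hookrightarrow A$. So the lattice of thick subcategories is atomic. Its atoms correspond to the closed points and, up to shift, to the objects $S$ as above.
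\end{ex}

\section{What remains}
\setcounter{subsection}{1}

Section~\ref{sec:test} adapts to any homogeneous surface. Proposition~\ref{prop:swap}, on the other hand, depends on the orthogonal of $\mcO$ being generated by just two line bundles, and we have no substitute for it elsewhere.

\begin{qn}
Is there a non-zero thick subcategory of $\sfD^\mathrm{b}(\PP^1\times\PP^1)$, or of $\sfD^\mathrm{b}(\PP^3)$, with vanishing Grothendieck group?
\end{qn}

For curves, Elagin and Lunts determine exactly which quivers arise \cite{EL21}. On the plane Riemann--Roch forces the Euler form of the quiver in Corollary~\ref{cor:quiver} to have rank at most three, and (C2) imposes further inequalities.

\begin{qn}
Which finite quivers are the Ext-quivers of configurations?
\end{qn}

\begin{thebibliography}{HRS96}

\bibitem[AB10]{AB10} D.~Arinkin and R.~Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. \textbf{10} (2010).

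\bibitem[Bei78]{Bei78} A.~Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. \textbf{12} (1978).

\bibitem[Bon23]{Bon23} L.~Bonfert, \emph{Derived projective covers and Koszul duality of simple-minded and silting collections}, arXiv:2309.00554.

\bibitem[Bri08]{Bri08} T.~Bridgeland, \emph{Stability conditions on $K3$ surfaces}, Duke Math. J. \textbf{141} (2008).

\bibitem[Br\"u07]{Bru07} K.~Br\"uning, \emph{Thick subcategories of the derived category of a hereditary algebra}, Homology Homotopy Appl. \textbf{9} (2007).

\bibitem[Ela24]{Ela24} A.~Elagin, \emph{Thick subcategories on weighted projective curves and nilpotent representations of quivers}, arXiv:2407.01207.

\bibitem[EL21]{EL21} A.~Elagin and V.~A.~Lunts, \emph{Thick subcategories on curves}, Adv. Math. \textbf{378} (2021), arXiv:2007.02134.

\bibitem[GS23]{GS23} S.~Gratz and G.~Stevenson, \emph{Approximating triangulated categories by spaces}, Adv. Math. \textbf{425} (2023), arXiv:2205.13356.

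\bibitem[HRS96]{HRS96} D.~Happel, I.~Reiten, and S.~O.~Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. \textbf{120} (1996).

\bibitem[Kas04]{Kas04} M.~Kashiwara, \emph{$t$-structures on the derived categories of holonomic $\mathcal{D}$-modules and coherent $\mcO$-modules}, Mosc. Math. J. \textbf{4} (2004).

\bibitem[KO15]{KO15} K.~Kawatani and S.~Okawa, \emph{Nonexistence of semiorthogonal decompositions and sections of the canonical bundle}, arXiv:1508.00564.

\bibitem[Kle74]{Kle74} S.~L.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974).

\bibitem[KY14]{KY14} S.~Koenig and D.~Yang, \emph{Silting objects, simple-minded collections, $t$-structures and co-$t$-structures for finite-dimensional algebras}, Doc. Math. \textbf{19} (2014).

\bibitem[Kra24]{Kra24} J.~Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024).

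\bibitem[Kra05]{Kra05} H.~Krause, \emph{The stable derived category of a noetherian scheme}, Compos. Math. \textbf{141} (2005).

\bibitem[LZ19]{LZ19} C.~Li and X.~Zhao, \emph{Birational models of moduli spaces of coherent sheaves on the projective plane}, Geom. Topol. \textbf{23} (2019).

\bibitem[MS08]{MS08} E.~Miller and D.~E.~Speyer, \emph{A Kleiman--Bertini theorem for sheaf tensor products}, J. Algebraic Geom. \textbf{17} (2008).

\bibitem[Nee92]{Nee92} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992).

\bibitem[Pir23]{Pir23} D.~Pirozhkov, \emph{Admissible subcategories of del Pezzo surfaces}, Adv. Math. \textbf{424} (2023), arXiv:2006.07643.

\bibitem[Rin76]{Rin76} C.~M.~Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra \textbf{41} (1976).

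\bibitem[Tho97]{Tho97} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. \textbf{105} (1997).

\end{thebibliography}

\end{document}
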